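\documentclass{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{tikz}
\usepackage[capitalize]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\K}{\ensuremath{\mathcal{K}}\xspace}
\newcommand{\ZZ}{\ensuremath{\mathbb Z}\xspace}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}\xspace}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\pcr}{pcr}
\DeclareMathOperator{\ocr}{ocr}
\DeclareMathOperator{\iocr}{iocr}
\DeclareMathOperator{\gen}{genus}
\newcommand{\crossing}{\textsc{Crossing Number}\xspace}
\newcommand{\genus}{\textsc{Genus}\xspace}
\newcommand{\uncut}{\textsc{Min-UnCut}\xspace}

\title{The hardness of approximating the crossing number and the genus of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

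\begin{abstract}
It is a long-standing question whether the crossing number of a graph can be approximated within a constant factor in polynomial time. We give a reduction from \uncut that preserves the approximation ratio up to a factor $1+o(1)$. Hence every constant ratio is \NP-hard under the Unique Games Conjecture, and a recently announced hardness theorem for \uncut removes the need for that conjecture. The result extends to the pair, odd and independent odd crossing numbers. A second reduction gives the same conclusion for the orientable genus, even of cubic graphs. Both reductions assemble a simplicial complex from copies of one triangulated square. Finally, assuming the Small-Set Expansion Hypothesis, we exclude constant ratios for the crossing number of cubic graphs.
\end{abstract}

\section{Introduction}

A graph is planar when it can be drawn on a sheet of paper with no two edges crossing. Many graphs are not, as anyone knows who has tried to connect three houses to three wells. There are two classical ways out. One is to stay on the paper and tolerate some crossings; the fewest that suffice is the \emph{crossing number} of the graph. The other is to forbid crossings but attach handles, over which edges pass as roads pass over a bridge; the fewest handles that suffice is the \emph{genus}. Formal definitions are in \cref{section:preliminaries}.

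Both numbers are \NP-hard to compute~\cite{GJ83,Thomassen89}, even for cubic graphs~\cite{Hlineny06,Thomassen97}. The next thing to ask is whether they can be approximated within a constant factor. The ratios of the known algorithms grow with the size of the graph, while the known \NP-hardness results leave room for a constant. See Chuzhoy and Tan~\cite{CT22} for the history of this question for the crossing number. For the genus of sparse graphs, Jing and Mohar~\cite[Section 1.1]{JM20} call it the major open problem.

\subparagraph*{Our work.}
We relate both questions to the following cut problem.

\begin{quote}
\uncut\\
\textbf{Input:} A graph $Q$.\\
\textbf{Output:} The minimum number $\tau(Q)$ of monochromatic edges over all colorings of $V(Q)$ with two colors.
\end{quote}

Our main result concerns drawings in the plane.

\begin{quote}
\crossing\\
\textbf{Input:} A simple unweighted graph $G$.\\
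\textbf{Output:} The minimum number $\crn(G)$ of crossings in a drawing of $G$.
\end{quote}

\begin{theorem}\label{theorem:crossing}
For all constants $\alpha\ge1$ and $\eps>0$, a polynomial-time $\alpha$-approximation for \crossing yields a polynomial-time $(\alpha+\eps)$-approximation for \uncut. The same holds for the pair, odd and independent odd crossing numbers.
\end{theorem}

For embeddings in surfaces we get the same statement, and here the degree can be bounded.

\begin{quote}
\genus\\
\textbf{Input:} A simple connected graph $G$.\\
\textbf{Output:} The minimum genus $\gen(G)$ of an orientable surface in which $G$ embeds.
\end{quote}

\begin{theorem}\label{theorem:genus}
For all constants $\alpha\ge1$ and $\eps>0$, a polynomial-time $\alpha$-approximation for \genus on cubic graphs yields a polynomial-time $(\alpha+\eps)$-approximation for \uncut.
\end{theorem}

Both theorems are unconditional and have elementary proofs. Together with the lower bounds for \uncut, recalled in \cref{theorem:uncut}, they answer the two questions.

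\begin{corollary}\label{corollary:main}
Each problem in \cref{theorem:crossing,theorem:genus} is \NP-hard to approximate
\begin{enumerate}
\item[(a)] within any constant factor smaller than $11/8$;
\item[(b)] within any constant factor, assuming the Unique Games Conjecture;
\item[(c)] within any constant factor, by the main theorem of~\cite{OpenAI26}.
\end{enumerate}
\end{corollary}

Part (c) rests on a recent preprint whose proof we have not checked. Nothing else in this paper depends on it.

The graphs behind \cref{theorem:crossing} have vertices of large degree, so that theorem leaves room for a ratio that depends only on the maximum degree. We exclude this too, but only under a stronger assumption.

\begin{theorem}\label{theorem:cubic}
Assuming the Small-Set Expansion Hypothesis, \crossing on cubic graphs is \NP-hard to approximate within any constant factor.
\end{theorem}

Our reductions from \uncut resemble the one with which Burton, Cabello, Kratsch and Pettersson~\cite{BCKP18} show that finding a 2-sphere in a simplicial complex is hard. They take many copies of one triangulated square and identify them along boundary paths and at single vertices, so that the consistency of a system of local choices becomes a topological property. The same two operations appear here, with two differences. A square now stores one bit, namely which of its sides faces up. Moreover, an inconsistency is not forbidden but has a fixed large price. For the crossing number we identify squares only at vertices: each square can then be turned over for free, yet a ring of them still separates the plane. For the genus we follow them in gluing squares along boundary paths, which we make long, so that incompatible orientations cost many handles.

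\subparagraph*{Related work.}
The closest earlier result for the crossing number is due to Cabello~\cite{Cabello13}, who proved that some constant ratio $c>1$ is \NP-hard, even for cubic graphs. The reduction of Garey and Johnson~\cite{GJ83} starts from linear arrangement. Combined with~\cite{RST12} it excludes constant ratios, but it needs both large degrees and the Small-Set Expansion Hypothesis. \Cref{theorem:crossing,theorem:cubic} each remove one of these requirements. For graphs with $n$ vertices and maximum degree $\Delta$, a randomized algorithm with ratio $2^{O((\log n)^{7/8}\log\log n)}\Delta^{O(1)}$ is known~\cite{CT22}. Simulating a heavy edge by parallel paths is a standard device~\cite{GJ83,Cabello13}. A single light edge is used to decide the side of a heavy cycle on which a subgraph lies in~\cite{CM13}, and the choice of sides in a two-page drawing is expressed as a cut problem in~\cite{BZ06}.

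Approximation algorithms for the genus and the Euler genus appear in~\cite{CKK97,CS13,KS15,JM20}. That a wide twisted band forces large orientable genus goes back to~\cite{ABY63,FHRR95}. Mohar and Schrijver~\cite{MS03} consider a graph embedded in a non-orientable surface of genus $h$. They show that its orientable genus is, up to $O(h^2)$, half the least number of times it meets a system of curves that cuts the surface into orientable pieces. Our estimates in \cref{section:genus} are an instance of this phenomenon. We prove them directly from the rank of the intersection form, a technique used for example in~\cite{FK22}. Cut problems have been encoded as problems about shortest homologous cycles in~\cite{CEN09,GT18}, and finding a shortest orienting curve is \NP-hard~\cite{BCF24}.

\subparagraph*{Organization.}
\Cref{section:preliminaries} collects the facts on drawings, surfaces and approximation that we need. \Cref{theorem:crossing,theorem:genus,theorem:cubic} are proved in \cref{section:crossing,section:genus,section:cubic}, respectively. \Cref{section:conclusion} discusses what remains open.

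\section{Background and notation}\label{section:preliminaries}

We write $[n]=\{1,\dots,n\}$. Two edges are \emph{disjoint} if they have no common end.

\subparagraph{Drawings.}
In a \emph{drawing}, vertices are distinct points of the plane and edges are polygonal arcs that contain no vertices other than their ends. Apart from common ends, two edges meet only in finitely many proper crossings, and no three edges cross at one point. The \emph{pair crossing number} $\pcr(G)$ is the minimum, over all drawings, of the number of pairs of edges that cross. The \emph{odd crossing number} $\ocr(G)$ counts only pairs that cross an odd number of times, and the \emph{independent odd crossing number} $\iocr(G)$ counts only disjoint pairs that do so; see~\cite{Schaefer}. By definition,
\begin{equation}\label{eq:chain}
\iocr(G)\le\ocr(G)\le\pcr(G)\le\crn(G).
\end{equation}

Fix a drawing and a point $o$ outside it. Let $C$ be a cycle of the graph and $a$ a point not on $C$. The parity of the number of crossings between $C$ and an arc from $a$ to $o$ in general position does not depend on the arc. We denote it by $w_C(a)\in\ZZ_2$. Thus an arc from $a$ to $b$ crosses $C$ exactly $w_C(a)+w_C(b)$ times modulo $2$. If $C$ is the symmetric difference of cycles $C'$ and $C''$ that avoid $a$, then $w_C(a)=w_{C'}(a)+w_{C''}(a)$. We use the following classical fact.

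\begin{theorem}[\cite{vK33,Hanani34}]\label{theorem:vk}
In any drawing of a subdivision of $K_{3,3}$, the total number of crossings between pairs of paths that represent disjoint edges of $K_{3,3}$ is odd.
\end{theorem}

\subparagraph{Surfaces.}
The facts below are standard; see~\cite{MT01}. A \emph{rotation system} of a connected graph is a cyclic order of the edges at each vertex. It determines a cellular embedding in an orientable surface whose genus $g$ satisfies $|V|-|E|+F=2-2g$, where $F$ is the number of faces. The genus of the graph is the minimum of $g$ over all rotation systems.

The first homology of this surface over $\ZZ_2$ has dimension $2g$ and carries the bilinear \emph{intersection form} $C\cdot C'$. By orientability $C\cdot C=0$. Vertex-disjoint cycles have product $0$. If two cycles meet in exactly one edge and its ends, contract that edge. Their product is $1$ precisely when their four edges at the new vertex alternate in its rotation.

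A graph of maximum degree three can be made cubic without changing its genus or its crossing number. While some vertex has smaller degree, we join it to the subdivision vertex of a new copy of $K_4$ with one subdivided edge. So it suffices to construct graphs of maximum degree three.

\subparagraph{Approximation.}
An \emph{$\alpha$-approximation} for a minimization problem returns a number between the optimum and $\alpha$ times the optimum. Our reductions from \uncut also convert solutions in polynomial time, so \cref{theorem:crossing,theorem:genus} hold equally for algorithms that return solutions. The Unique Games Conjecture~\cite{Khot02} is used only through \cref{theorem:uncut}. The Small-Set Expansion Hypothesis~\cite{RS10}, which implies it, is used only through \cref{theorem:sse}.

\section{Hardness of Crossing Number}\label{section:crossing}

This section proves \cref{theorem:crossing}. We first record what is known about the problem from which we reduce.

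\begin{theorem}\label{theorem:uncut}
\uncut is \NP-hard to approximate
\begin{enumerate}
\item[(a)] within any constant factor smaller than $11/8$~\cite{HHMOW17};
\item[(b)] within any constant factor, assuming the Unique Games Conjecture~\cite{Khot02,KKMO07};
\item[(c)] within any constant factor, according to the preprint~\cite{OpenAI26}.
\end{enumerate}
\end{theorem}

Some of these results are stated for weighted systems of equations $a_i+a_j=b$ over $\ZZ_2$. The translation is standard: weights are rounded to multiplicities, and each equation becomes a path of length two if $b=0$ and of length three if $b=1$. Joining components by bridges does not change $\tau$, and bipartite graphs are easy to recognize. Here and in \cref{section:genus} we therefore fix a simple connected graph $Q$ with vertex set $[n]$, with $m$ edges, and with $\tau=\tau(Q)\ge1$.

Let $\sigma$ be a square with corners $\ell,x,r,y$ in cyclic order, triangulated by the diagonal $xy$. For each $i\in[n]$ we take a copy $\sigma_i$ with corners $\ell_i,x_i,r_i,y_i$, and proceed as follows; see \cref{fig:ring}.
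\begin{itemize}
\item For each $i\in[n-1]$ we identify $r_i$ with $\ell_{i+1}$ and call the resulting vertex $p_i$. We also put $p_0=\ell_1$ and $p_n=r_n$.
\item We add a vertex $z$ and the edges $zp_0$ and $zp_n$. The 1-skeleton of the complex built so far is the \emph{frame}.
\item For each edge $ij$ of $Q$ with $i<j$ we add the edge $x_iy_j$, called a \emph{link}.
\end{itemize}
Let $H$ be the resulting graph, and let $W\ge m$ be an integer. We obtain the simple graph $G$ from $H$ by replacing each frame edge with a \emph{bundle} of $W$ internally disjoint paths of length two.

\begin{figure}
\centering
\begin{tikzpicture}[scale=1.25,v/.style={circle,fill,inner sep=1.4pt}]
\node[v,label=above:$p_0$] (p0) at (0,0) {};
\node[v,label=above:$p_1$] (p1) at (2,0) {};
\node[v,label=above:$p_2$] (p2) at (4,0) {};
\node[v,label=above:$p_3$] (p3) at (6,0) {};
\node[v,label=above:$x_1$] (x1) at (1,.6) {};
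\node[v,label=below:$y_1$] (y1) at (1,-.6) {};
\node[v,label=above:$y_2$] (y2) at (3,.6) {};
\node[v,label=below:$x_2$] (x2) at (3,-.6) {};
\node[v,label=above:$x_3$] (x3) at (5,.6) {};
\node[v,label=below right:$y_3$] (y3) at (5,-.6) {};
\node[v,label=below:$z$] (z) at (3,-1.9) {};
\draw[very thick] (p0)--(x1)--(p1)--(y2)--(p2)--(x3)--(p3);
\draw[very thick] (p0)--(y1)--(p1)--(x2)--(p2)--(y3)--(p3);
\draw[very thick] (x1)--(y1) (x2)--(y2) (x3)--(y3);
\draw[very thick] (p0) .. controls (-.6,-1.9) and (1,-1.9) .. (z);
\draw[very thick] (p3) .. controls (6.6,-1.9) and (5,-1.9) .. (z);
\draw[dashed] (x1) to[bend left=30] (y2);
\draw[dashed] (x2) to[bend right=20] (y3);
\draw[dashed] (x1)--(1.5,-.3) .. controls (2.2,-1.6) and (4.4,-1.7) .. (y3);
\end{tikzpicture}
\caption{The graph $H$ when $Q$ is a triangle. Links are dashed. The second square is turned over, and the link of the monochromatic edge $13$ crosses the frame.}
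\label{fig:ring}
\end{figure}

\begin{lemma}\label{lemma:cr-upper}
We have $\crn(G)\le W\tau+\binom m2$.
\end{lemma}

\begin{proof}
Take a coloring $a\colon[n]\to\ZZ_2$ with $\tau$ monochromatic edges. We draw on the sphere, which is equivalent to drawing in the plane. Place $z,p_0,\dots,p_n$ on the equator in this order, and draw $zp_0$ and $zp_n$ along the equator. Draw $\sigma_i$ as a thin diamond around the arc from $p_{i-1}$ to $p_i$, with $x_i$ in the north if $a(i)=1$ and in the south otherwise. The frame has no crossings. Besides the triangles it has two faces, north and south, and each is a disk bounded by a cycle.

Consider a link $x_iy_j$. If $a(i)\ne a(j)$, its ends lie on the boundary of the same disk. If $a(i)=a(j)$, then the vertex $y_j$ and the edge $y_ip_i$ lie on the boundary of the same disk. In that case we lead the link from $x_i$ through the triangle $x_iy_ip_i$ to an interior point of $y_ip_i$, where it crosses that edge. We choose these initial arcs so that they meet only at their starting vertices.

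What remains of each link must join two boundary points of one of the two disks. Regard each disk as round and use straight chords, slightly perturbed to avoid triple points. Any two links then cross at most once. Finally, draw each bundle close to its frame edge. The link of a monochromatic edge crosses $W$ bundle edges, and the other links cross none.
\end{proof}

For the converse we read a coloring from a drawing. In a drawing of a subdivision of $H$ we regard each edge of $H$ as the curve traced by its path.

\begin{lemma}\label{lemma:parity}
Suppose that a subdivision of $H$ is drawn so that any two disjoint frame edges cross an even number of times. Then there are at least $\tau$ links that cross some frame edge disjoint from them an odd number of times.
\end{lemma}

\begin{proof}
Let $C$ be the cycle $z\,p_0\,y_1\,p_1\cdots y_n\,p_n$. Let $B_j$ be the boundary of $\sigma_j$, and let $C_j$ be the symmetric difference of $C$ and $B_j$. Thus $C_j$ is the cycle obtained from $C$ by using $x_j$ in place of $y_j$. We color each $i\in[n]$ with $a(i)=w_C(x_i)$.

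Fix $j\in[n]$. The graph $C\cup B_j$ consists of three paths from $p_{j-1}$ to $p_j$, passing through $x_j$, $y_j$ and $z$, respectively. Join the point $o$ to these three vertices by arcs in general position. This gives a drawing of a subdivision of $K_{3,3}$ with classes $\{p_{j-1},p_j,o\}$ and $\{x_j,y_j,z\}$.

We evaluate the sum in \cref{theorem:vk}. Two disjoint edges of $K_{3,3}$ that avoid $o$ are represented by vertex-disjoint paths in the frame, so they cross an even number of times. The edges of $K_{3,3}$ disjoint from $ox_j$ form $C$, those disjoint from $oy_j$ form $C_j$, and those disjoint from $oz$ form $B_j$. Hence
\begin{equation}\label{eq:theta}
w_C(x_j)+w_{C_j}(y_j)+w_{B_j}(z)=1 .
\end{equation}

Now let $i\ne j$. Walking along the ring away from $\sigma_j$ gives a path in the frame from $x_i$ to $z$ that is vertex-disjoint from $B_j$. It crosses $B_j$ an even number of times, so $w_{B_j}(x_i)=w_{B_j}(z)$. With~\eqref{eq:theta} we get
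\[
w_{C_j}(x_i)+w_{C_j}(y_j)
= w_C(x_i)+w_{B_j}(z)+w_{C_j}(y_j)
= a(i)+a(j)+1 .
\]
So if $ij$ is a monochromatic edge of $Q$, then its link $x_iy_j$ crosses $C_j$, and therefore some edge of $C_j$, an odd number of times. That edge is disjoint from the link because $C_j$ contains neither $x_i$ nor $y_j$. There are at least $\tau$ monochromatic edges.
\end{proof}

\begin{lemma}\label{lemma:cr-lower}
We have $\iocr(G)\ge W\tau$.
\end{lemma}

\begin{proof}
Fix a drawing of $G$, and call a pair of edges \emph{odd} if they are disjoint and cross an odd number of times. Let $s$ be the number of odd pairs formed by a link and a bundle edge. Let $t$ be the number of odd pairs formed by edges of two different bundles.

Keep all links, and keep one path from each bundle, chosen uniformly and independently. This leaves a drawing of a subdivision of $H$. Let $X$ and $Y$ be the numbers of surviving odd pairs of the first and second kind, so that $\mathbb E[X]=s/W$ and $\mathbb E[Y]=t/W^2$.

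If $Y=0$, then the paths chosen for any two disjoint frame edges cross an even number of times. By \cref{lemma:parity}, at least $\tau$ links then form an odd pair with an edge of a chosen path, so $X\ge\tau$. If $Y\ge1$, then $WY\ge m\ge\tau$. In both cases $X+WY\ge\tau$, and taking expectations gives $(s+t)/W\ge\tau$.
\end{proof}

Set $W=m^3$, so that $G$ can be built in polynomial time. By \cref{lemma:cr-upper,lemma:cr-lower} and~\eqref{eq:chain}, each of the four crossing numbers of $G$ lies between $W\tau$ and $(1+1/m)W\tau$. Dividing the output of an $\alpha$-approximation by $W$ thus approximates $\tau$ within $(1+1/m)\alpha$. Instances with $m<\alpha/\eps$ are solved by exhaustive search. This proves \cref{theorem:crossing}.

To convert a drawing into a coloring, use conditional expectations to find a choice of paths with $X+WY\le(s+t)/W$. If $Y=0$, take the coloring from \cref{lemma:parity}; otherwise take any coloring. It has at most $(s+t)/W$ monochromatic edges.

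\section{Hardness of Genus}\label{section:genus}

We now prove \cref{theorem:genus}. Let $W\ge3$ be an integer and put $M=m(W+2)$. This time $\sigma$ is the square $[0,M]^2$, divided into unit squares, each of which is split by its diagonal of slope $1$. Number the edges of $Q$ as $e_1,\dots,e_m$. The \emph{port} of $e_j$ is the interval
\[
I_j=\bigl[(j-1)(W+2)+1,\ j(W+2)-1\bigr].
\]
The ports have length $W$, are pairwise disjoint, and lie in the interior of $[0,M]$.
\begin{itemize}
\item For each $i\in[n]$ we take a copy $\sigma_i$ of $\sigma$.
\item For each edge $e_j=ii'$ we identify the path $I_j\times\{0\}$ in $\sigma_i$ with the same path in $\sigma_{i'}$, matching points with equal coordinates. We call its edges \emph{port edges}.
\end{itemize}
The result is a simplicial complex \K that triangulates a connected surface with boundary. It arises from $n$ disks by $m$ gluings along disjoint arcs, so its Euler characteristic is $n-m$. Every point of \K keeps well-defined coordinates in $[0,M]^2$. A vertex or edge is \emph{interior} if it is not contained in the boundary of \K.

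Let $G$ be the dual graph of \K, with a vertex for each triangle and an edge for each interior edge. It is simple and connected and has maximum degree three. The triangles around an interior vertex $v$ form a cycle $C_v$ in $G$.

An orientation of a triangle orders its sides cyclically. Orienting all triangles therefore defines a rotation system of $G$, and every rotation system arises in this way. Given such orientations, call an interior edge of \K \emph{twisted} if its two triangles induce the same direction on it. We note two facts.
\begin{itemize}
\item Every interior vertex $v$ is incident with an even number of twisted edges. Indeed, compare each triangle at $v$ with a fixed orientation of the disk around $v$; the outcome changes exactly at the twisted edges. If there are none, then $C_v$ bounds a face of the embedding of $G$.
\item Give each triangle a sign according to whether it is oriented clockwise in the coordinates. An interior edge other than a port edge is twisted exactly when its triangles have different signs. A port edge is twisted exactly when they have equal signs, because both triangles lie above it.
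\end{itemize}

\begin{lemma}\label{lemma:genus-upper}
We have $2\gen(G)\le(W-1)\tau+m$.
\end{lemma}

\begin{proof}
Take an optimal coloring of $Q$, and orient all triangles of $\sigma_i$ clockwise or counterclockwise according to the color of $i$. The twisted edges are exactly the port edges that belong to the $\tau$ monochromatic edges. They are incident with $(W-1)\tau$ interior vertices. If \K has $N$ interior vertices, the embedding therefore has at least $N-(W-1)\tau$ faces.

The boundary of \K has as many vertices as edges, so $N-|E(G)|+|V(G)|=n-m$. The genus $g$ of the embedding thus satisfies $2-2g\ge n-m-(W-1)\tau$. The claim follows since $n\ge2$.
\end{proof}

For the lower bound, fix any orientations of the triangles, and let $g$ be the genus of the resulting embedding. Consider the equivalence relation on twisted edges generated by sharing an interior vertex. We call its classes \emph{seams}. A seam is connected and has even degree at every interior vertex. Its projections to the two coordinate axes are closed intervals. The \emph{span} $\lambda(S)$ of a seam $S$ is the length of the longer one.

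\begin{lemma}\label{lemma:rank}
We have $2g\ge\sum_S\max\{0,\lambda(S)-2\}$, where the sum is over all seams.
\end{lemma}

\begin{proof}
Let $D$ be the graph on the interior vertices of \K whose edges are the twisted edges between them. We claim that $C_u\cdot C_v=1$ exactly when $uv$ is an edge of $D$.

The product is $0$ when $u=v$. It is also $0$ when $u$ and $v$ are distinct and not adjacent in \K, because the cycles are then vertex-disjoint. Otherwise the cycles share only the two triangles $uva$ and $uvb$ on the edge $uv$ and the edge of $G$ between them. Name the edges of $G$ after those of \K. By symmetry, assume that the rotation at the first triangle is $(uv,va,ua)$. The rotation at the second is $(uv,vb,ub)$ if $uv$ is twisted and $(uv,ub,vb)$ if not. Contracting $uv$ gives the rotation $(va,ua,vb,ub)$ in the first case and $(va,ua,ub,vb)$ in the second. The cycles alternate in the first case only, which proves the claim.

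The adjacency matrix of $D$ over $\ZZ_2$ is therefore a matrix of products in a space of dimension $2g$, and its rank is at most $2g$. This rank is the sum of the ranks of the components of $D$. If $v_0,\dots,v_k$ is a shortest path in a component, then rows $v_0,\dots,v_{k-1}$ and columns $v_1,\dots,v_k$ form a triangular matrix with ones on the diagonal. So $2g$ is at least the sum of the diameters of the components.

A seam $S$ with $\lambda(S)>2$ has more than one edge, so each of its edges has an interior end. Its interior vertices form a component of $D$, and different seams give different components. Along an edge each coordinate changes by at most one. Hence two interior vertices of $S$ differ by at least $\lambda(S)-2$ in some coordinate, and their distance in $D$ is at least $\lambda(S)-2$.
\end{proof}

\begin{lemma}\label{lemma:genus-lower}
We have $2g\ge(W-2)\tau$.
\end{lemma}

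\begin{proof}
If the vertical projection of some seam is all of $[0,M]$, then \cref{lemma:rank} gives $2g\ge M-2\ge mW$ and we are done. Assume that there is no such seam. Call an edge of $Q$ \emph{broken} if its port is contained in the horizontal projection of some seam. We show that every odd cycle of $Q$ has a broken edge.

Let $i_1,\dots,i_k$ be an odd cycle, with indices modulo $k$. Choose a number $\xi_t$ in the interior of the port of $i_ti_{t+1}$ for each $t$, and choose $\eta$ with $0<\eta<M$. Inside $\sigma_{i_t}$, draw the polygonal arc
\[
(\xi_{t-1},0),\quad(\xi_{t-1},\eta),\quad(\xi_t,\eta),\quad(\xi_t,0).
\]
These arcs form a closed curve $\gamma$ in the interior of \K. For generic parameters it avoids the vertices and crosses the edges transversally. Along $\gamma$ the sign of the current triangle changes an even number of times, and exactly $k$ port edges are crossed. By the second fact above, $\gamma$ crosses twisted edges an odd number of times. So it crosses some seam $S$ an odd number of times.

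Varying the parameters moves $\gamma$ by a homotopy in the interior of \K. Since $S$ has even degree at each interior vertex, this preserves the parity of the number of crossings with $S$. Thus $\gamma$ meets $S$ for every generic choice of parameters. If no edge of the cycle were broken, we could choose every $\xi_t$ outside the horizontal projection of $S$ and $\eta$ outside its vertical projection. Then $\gamma$ would miss $S$, a contradiction.

Removing the broken edges therefore makes $Q$ bipartite, so there are at least $\tau$ of them. Assign each to one seam whose horizontal projection contains its port. A seam that receives $b\ge1$ edges has span at least $bW$, and contributes at least $b(W-2)$ to the sum in \cref{lemma:rank}.
\end{proof}

Set $W=m^2+2$, so that $G$ has polynomial size. \Cref{lemma:genus-upper,lemma:genus-lower} give
\[
m^2\tau\le2\gen(G)\le(m^2+m+1)\tau .
\]
After making $G$ cubic, \cref{theorem:genus} follows as in the previous section. Given an embedding, we obtain a coloring by properly coloring the unbroken edges; in the first case of \cref{lemma:genus-lower} any coloring will do. With \cref{theorem:uncut}, this also completes the proof of \cref{corollary:main}.

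\section{Crossing Number on cubic graphs}\label{section:cubic}

In \cref{section:crossing} a square can be turned over for free because whole bundles meet at the vertices $p_i$. This is not available in bounded degree. To prove \cref{theorem:cubic} we combine the squares of \cref{section:genus} with Leighton's separator bound for the crossing number~\cite{Leighton84}. We start from the following theorem of Raghavendra, Steurer and Tulsiani, in the form used for layout problems in~\cite{APW12}.

\begin{theorem}[\cite{RST12}]\label{theorem:sse}
Assume the Small-Set Expansion Hypothesis. There is a constant $c>0$ such that, for every sufficiently small $\eps>0$ and every integer $q\ge2$, it is \NP-hard to distinguish the following cases for a regular multigraph $Q$ with $n$ vertices and $m$ edges.
\begin{description}
\item[Yes:] $V(Q)$ can be split into $q$ parts of equal size with at most $2\eps m$ edges between different parts.
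\item[No:] At least $c\sqrt\eps\,m$ edges leave each set $U\subseteq V(Q)$ with $n/10\le|U|\le9n/10$.
\end{description}
\end{theorem}

Take $\eps$ small enough that also $c\sqrt\eps\le3/10$, and put $q=\lceil\eps^{-2}\rceil$. Let $Q$ be an instance of degree $d=2m/n$. A \emph{tile} is the dual graph of the square $[0,d]^2$, triangulated as before. Its \emph{terminals} are the $d$ triangles with an edge on the bottom side. They are pairwise non-adjacent and have degree at most two. Take one tile for each vertex of $Q$. For each edge of $Q$ add a \emph{link} between terminals of the corresponding tiles, using every terminal once. The resulting graph $G$ is simple, has maximum degree at most three, and has $2d^2n=8m^2/n$ vertices.

\begin{lemma}\label{lemma:sse-yes}
In the yes-case, $\crn(G)\le4\eps^2m^2$.
\end{lemma}

\begin{proof}
Stand the squares on a horizontal line, with the squares of each part consecutive. Draw the links as semicircles below the line, so that any two cross at most once. Links between different parts have at most $2\eps^2m^2$ crossings among themselves. A link within one part can cross only the at most $2m/q$ links with an end in that part. This adds at most $2m^2/q\le2\eps^2m^2$ crossings.
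\end{proof}

\begin{lemma}\label{lemma:sse-no}
In the no-case, $\crn(G)\ge c^2\eps m^2/72-8m^2/n$.
\end{lemma}

\begin{proof}
First, a partition of a tile into two sets containing $a$ and $b$ terminals cuts at least $\min\{a,b\}$ of its edges. To see this, note that the triangles in a row, or in a column, of unit squares form a path in the tile. If every row contains a cut edge, at least $d$ edges are cut. Otherwise some row lies within one set, and each column whose terminal is in the other set contains a cut edge.

Take an optimal drawing of $G$ and turn its crossings into vertices. This gives a planar graph with $N=8m^2/n+\crn(G)$ vertices. By the weighted planar separator theorem~\cite{LT79}, these can be partitioned into sets $A$, $B$ and $Z$ such that no edge joins $A$ to $B$, neither $A$ nor $B$ contains more than two thirds of the $2m$ terminals, and $s=|Z|\le\sqrt{8N}$. It suffices to show that $s\ge c\sqrt\eps\,m/3$. We may assume $s\le m/10$, since otherwise this holds by the choice of $\eps$.

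An edge of $G$ with exactly one end in $A$ passes through or ends at a vertex of $Z$, so there are at most $3s$ such edges. Let $U$ be the set of vertices of $Q$ whose tile has more than half of its terminals in $A$. Call a terminal \emph{misplaced} if it lies outside $A$ and its tile belongs to $U$, or it lies in $A$ and its tile does not. By the first paragraph, there are at most as many misplaced terminals as cut edges inside tiles. The link of an edge leaving $U$ is cut or has a misplaced end. Hence at most $3s$ edges of $Q$ leave $U$.

The number of terminals in $A$ lies between $2m/3-s$ and $4m/3$, and differs from $d|U|$ by at most $3s$. So $m/5\le d|U|\le9m/5$, that is, $n/10\le|U|\le9n/10$. In the no-case this forces $3s\ge c\sqrt\eps\,m$.
\end{proof}

Instances with $n$ below any fixed constant can be decided by exhaustive search. For large $n$, the bounds in \cref{lemma:sse-yes,lemma:sse-no} differ by a factor of at least $c^2/(400\eps)$. As $\eps$ can be arbitrarily small, \cref{theorem:cubic} follows.

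\section{Conclusion}\label{section:conclusion}

The reductions from \uncut have polynomial size, so they also transfer ratios that grow with the input. In particular, an $o(\sqrt{\log n})$-approximation for the crossing number or the genus would improve on the $O(\sqrt{\log n})$-approximation for \uncut in~\cite{ACMM05}. Moreover, the bundles do not cross each other in the drawing of \cref{lemma:cr-upper}. Hence \cref{theorem:crossing} also holds for the multiple edge insertion problem~\cite{CH17}, in which a given planar subgraph must be drawn without crossings.

The main question we leave open is whether \cref{theorem:cubic} can be proved from the Unique Games Conjecture, or with no assumption. It would also be interesting to know whether the crossing number of graphs of unbounded degree admits a polylogarithmic approximation.

Finally, orientability is essential in \cref{section:genus}. Capping the boundary of \K with disks embeds $G$ in a surface of Euler genus at most $m$, whatever the value of $W$. Our construction therefore gives no lower bound for approximating the Euler genus.

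\end{document}
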